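\documentclass[oneside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{assum}[thm]{Assumption}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\s}{\mathfrak s}
\newcommand{\lsw}{\lambda_{\mathrm{SW}}}
\newcommand{\h}{\operatorname{h}}
\newcommand{\PD}{\operatorname{PD}}
\newcommand{\Tors}{\operatorname{Tors}}
\newcommand{\ind}{\operatorname{ind}}

\title[Positive scalar curvature and spherical space forms]{Positive scalar curvature on a homology $S^1\times S^3$ and homology cobordisms to spherical space forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

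\begin{document}

\begin{abstract}
Let $X$ be a homology $S^1\times S^3$ with a metric of positive scalar curvature. We prove that any integral homology sphere generating $H_3(X;\Z)$ is homology cobordant to the connected sum of $\lsw(X)$ copies of the Poincar\'e sphere. This strengthens obstructions of J.~Lin and of Konno--Taniguchi, which determine only Seiberg--Witten invariants of this homology cobordism class. The result is a case of a sharp theorem that makes no assumption on the hypersurfaces of $X$ and that also restricts $\pi_1(X)$.
\end{abstract}

\maketitle

\section{Introduction}

Which closed $4$-manifolds carry a metric of positive scalar curvature (a ``psc metric'')? We study this question for the following class of manifolds, where the signature is zero and the ordinary Seiberg--Witten invariant is not available.

\begin{assum}\label{assumption}
$X$ is a closed, oriented, smooth $4$-manifold with the integral homology of $S^1\times S^3$. A generator of $H_3(X;\Z)$ and a spin structure on $X$ have been fixed.
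\end{assum}

A \emph{cross-section} of $X$ is a closed, connected, oriented $3$-manifold $Y\subset X$ representing the fixed generator. It inherits a spin structure $\s$. Let $\lsw(X)$ be the Casson-type invariant of Mrowka--Ruberman--Saveliev \cite{MRS}, and let $\h$ be the Fr{\o}yshov invariant \cite{Froyshov}. If $X$ has a psc metric and a cross-section $Y$ with $b_1(Y)=0$, the following constraints are known.
\begin{enumerate}[(a)]
\item $\lsw(X)+\h(Y,\s)=0$. This is the main theorem of J.~Lin \cite{Lin}. Lin--Ruberman--Saveliev \cite[Theorem B]{LRS} extended it to spin manifolds with the rational homology of $S^1\times S^3$.
\item Spin $4$-manifolds bounded by $(Y,\s)$ satisfy a $10/8$-type inequality involving $\h(Y,\s)$ (Konno--Taniguchi \cite{KT1}).
\item The Seiberg--Witten Floer stable homotopy type of $(Y,\s)$ is locally equivalent to a formal suspension of $S^0$ determined by $\lsw(X)$ (Konno--Taniguchi \cite{KT2}).
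\end{enumerate}

Statements (a) and (c) compute certain invariants of the homology cobordism class of $Y$. The aim of this paper is to determine the class itself, and to treat also those $X$ in which no cross-section has $b_1=0$.

By a \emph{spherical sum} we mean a connected sum of oriented spherical space forms $S^3/\Gamma$. Let $\tilde X$ be the infinite cyclic cover of $X$ and let $t$ be the positive generator of its deck group. Our main result is the following.

\begin{thm}\label{main}
Suppose that $X$ satisfies Assumption \ref{assumption} and has a psc metric. Then there are a spherical sum $S$, a spin structure $\mathfrak t$ on $S$ and an orientation preserving diffeomorphism $\varphi$ of $(S,\mathfrak t)$, whose mapping torus is a homology $S^1\times S^3$, with the following properties.
\begin{enumerate}[(i)]
\item $\lsw(X)+\h(S,\mathfrak t)=0$.
\item The $\Z$-torsion subgroup of $H_1(\tilde X;\Z)$, with the action of $t$, is isomorphic to $H_1(S;\Z)$ with the action of $\varphi_*$.
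\item For every cross-section $Y$ with $b_1(Y)=0$, there is a smooth spin rational homology cobordism from $(Y,\s)$ to $(S,\mathfrak t)$. If $H_1(Y;\Z)\to H_1(\tilde X;\Z)$ is injective, it can be chosen to be an integral homology cobordism.
\end{enumerate}
\end{thm}

Parts (i) and (iii) imply (a). For integral homology spheres they give a complete answer. Orient the Poincar\'e sphere $P=\Sigma(2,3,5)$ as the link of a singularity, and let $\Theta^3_\Z$ be the homology cobordism group.

\begin{cor}\label{poincare}
If $X$ has a psc metric and a cross-section $Y$ that is an integral homology sphere, then
\[
[Y]=\lsw(X)\cdot[P]\quad\text{in }\Theta^3_\Z .
\]
Consequently, a class in $\Theta^3_\Z$ is represented by a cross-section of a psc homology $S^1\times S^3$ if and only if it is a multiple of $[P]$.
\end{cor}

Thus $\lsw(X)$ determines every homology cobordism invariant of $Y$, including those that come from instanton theory.

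\begin{ex}
Let $Y=\Sigma(2,3,12k+5)$ with $k\ge1$. Manolescu's calculation \cite{Man14} shows that its Floer homotopy type is locally equivalent to that of $P$, so the Floer-theoretic invariants in (a) and (c) do not tell $Y$ from $P$. However, the manifolds $\Sigma(2,3,6j-1)$, $j\geq 1$, are linearly independent in $\Theta^3_\Z$ \cite{Furuta}. Hence no homology $S^1\times S^3$ with cross-section $Y$ has a psc metric.
\end{ex}

Part (ii) and its proof give an obstruction of a different kind. It depends only on $\pi=\pi_1(X)$, because $H_1(\tilde X;\Z)=\pi'/\pi''$.

\begin{cor}\label{group}
If $X$ has a psc metric, then $\pi'/\pi''$ contains no element of order $4$. Moreover, for each odd prime $p$, the characteristic polynomial of $t$ on $\Tors(\pi'/\pi'')\otimes\mathbb F_p$ is a product of polynomials of the form $t^r+1$.
\end{cor}

\begin{rmk}
Every triple $(S,\mathfrak t,\varphi)$ allowed by Theorem \ref{main} occurs. Indeed, the space of psc metrics on $S$ is path connected \cite{BK}, so the mapping torus of $\varphi$ has a psc metric. We do not claim that (i)--(iii) suffice for a given $X$ to have one.
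\end{rmk}

\begin{rmk}
Konno and Taniguchi prove (c) for spin rational homology $S^1\times S^3$'s. Our Theorem \ref{rational} holds in that generality. It implies (c), because the Floer homotopy type of a psc rational homology sphere is a formal suspension of $S^0$ \cite{Man03}. A proof of (c) by minimal hypersurfaces was anticipated in \cite[Remark 1.2]{KT2}.
\end{rmk}

Let us outline the argument. A stable minimal hypersurface in $X$ is the connected sum of a spherical sum $N$ and copies of $S^1\times S^2$. Attaching handles to remove the latter gives a rational homology cobordism from $Y$ to $N$. The main difficulty is that $N$ may have much more first homology than $Y$. Let $K\subset H_1(N)$ be the subgroup that dies in the right half of $\tilde X$. We show that $K$ is a direct summand and that the Heegaard Floer correction terms of $N$ are constant along certain cosets of $K$. The Fourier coefficients of these correction terms are Reidemeister torsions of the summands of $N$, and none of them vanishes. From this we deduce that $K$ is killed by an explicit cobordism from $N$ to a smaller spherical sum $S$. Using that cobordism in place of the right half of $\tilde X$ produces the integral homology cobordism.

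Several ingredients come from earlier work. Minimal hypersurfaces were applied to this problem by Ruberman (see the acknowledgement in \cite{Lin}) and in \cite{LRS}. Bamler--Li--Mantoulidis \cite{BLM} remove $S^1\times S^2$ summands from such hypersurfaces by surgery. The idea of separating connected summands by the nonvanishing of Fourier transformed correction terms is due to Miller Eismeier \cite{ME}, who used it for sums of lens spaces. For sums of lens spaces, our Theorem \ref{realization} is also close to results that Donald \cite{Donald} and Aceto--Celoria--Park \cite{ACP} obtained from lattice embeddings.

Section 2 collects the background material. Section 3 deals with the minimal hypersurface, and is the only place where curvature is used. Section 4 constructs the cobordisms between spherical sums, and Section 5 deduces Theorem \ref{main} and its corollaries. The appendix contains a calculation with Reidemeister torsion that proves Proposition \ref{rigidity}.

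\section{Preliminaries}

\subsection{Notation and the homology of the cyclic cover}
Manifolds are smooth and oriented. Homology has integer coefficients unless others are shown. For a cross-section $Y$, let $W(Y)$ be the cobordism obtained by cutting $X$ along $Y$, and let $i_0,i_1$ be the maps on homology induced by its incoming and outgoing ends. The cover $\tilde X$ is the union of copies $W_n=t^nW_0$ of $W(Y)$, with the outgoing end of $W_n$ glued to the incoming end of $W_{n+1}$. We put
\[
X_-(Y)=\bigcup_{n<0}W_n,\qquad X_+(Y)=\bigcup_{n\ge0}W_n .
\]
Consider the exact sequence
\[
\cdots\to H_j(Y)\xrightarrow{\,i_1-i_0\,}H_j(W(Y))\to H_j(X)\to H_{j-1}(Y)\to\cdots .
\]
Here $H_3(W(Y))\to H_3(X)$ is onto, $H_2(X)=0$, and $H_1(X)\to H_0(Y)$ is bijective. Therefore
\begin{equation}\label{iso}
i_1-i_0:H_j(Y)\xrightarrow{\ \cong\ }H_j(W(Y)),\qquad j=1,2 .
\end{equation}
If $X$ has only the rational homology of $S^1\times S^3$, then \eqref{iso} holds over $\Q$.

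The next lemma is familiar from the theory of Seifert hypersurfaces; compare \cite{Farber}.

\begin{lem}\label{cover}
Let $X$ satisfy Assumption \ref{assumption}, let $Y$ be any cross-section, and let $H=H_1(Y)$. There is an endomorphism $e$ of $H$ with the following properties.
\begin{enumerate}[(i)]
\item $i_0(ex)=i_1((e-1)x)$ for all $x\in H$.
\item The maps $H\to H_1(X_-(Y))\to H_1(\tilde X)$ can be identified with the localization maps of $\Z[e]$-modules
\[
H\to H[e^{-1}]\to H[e^{-1},(e-1)^{-1}],
\]
and $t$ acts on the last group as $e(e-1)^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Identify $H_1(W(Y))$ with $H$ by \eqref{iso}, and put $e=i_1$. Then $i_0=e-1$, which gives (i). By Mayer--Vietoris,
\[
H_1(X_-(Y))\cong H[t^{-1}]/\big(t^{-1}e-(e-1)\big),
\]
and $H_1(\tilde X)$ is obtained from this by inverting $t^{-1}$. The relation reads $e(1-t^{-1})=1$. So it inverts $e$ and sets $t^{-1}=(e-1)e^{-1}$, and inverting $t^{-1}$ then amounts to inverting $e-1$. The inclusion of $Y$ induces the localization map multiplied by the unit $e$, which we absorb into the identification.
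\end{proof}

\subsection{The invariant $\lsw(X)$}
Let $X$ be a spin rational homology $S^1\times S^3$ with a psc metric $g$. Choose any cross-section $Y$ and a compact spin $4$-manifold $Z$ with boundary $(Y,\s)$. Write $\ind(\cdot)$ for the complex $L^2$-index of the spin Dirac operator. The number
\[
w(X,g)=\ind\big(Z\cup_YX_+(Y)\big)+\tfrac18\operatorname{sign}(Z)
\]
does not depend on $Y$ or $Z$; see \cite{MRS} and \cite[Section 2.1]{LRS}. Since a psc metric admits no irreducible monopoles, the definition of $\lsw$ reduces to
\begin{equation}\label{lambda}
\lsw(X)=-w(X,g).
\end{equation}
We follow the sign conventions of \cite{LRS}, in which $\lsw(S^1\times P)=1$ and $\h(P)=-1$. The invariant $\h$ is a homomorphism on the spin rational homology cobordism group \cite{Froyshov}.

\subsection{Correction terms}
Let $M$ be a rational homology $3$-sphere. We use the following properties of the correction terms $d(M,\mathfrak u)\in\Q$ of its spin$^c$ structures \cite[Theorem 1.2]{OS}. They define a homomorphism on the spin$^c$ rational homology cobordism group, and they are invariant under conjugation. Also, $d\equiv(c_1^2-\operatorname{sign})/4 \pmod 2$, where the right side is computed on any spin$^c$ $4$-manifold bounded by $(M,\mathfrak u)$.

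Distinct spin structures on $M$ induce distinct spin$^c$ structures. When $M$ has a spin structure $\s$, we define
\[
f_M:H_1(M)\to\Q,\qquad f_M(x)=d(M,\s+\PD x)-d(M,\s).
\]
This function is even, changes sign when the orientation is reversed, and satisfies $f_{M\#M'}(x+x')=f_M(x)+f_{M'}(x')$. The congruence above gives
\begin{equation}\label{polar}
\tfrac12\big(f_M(x+y)-f_M(x)-f_M(y)\big)\equiv\ell(x,y)\pmod 1,
\end{equation}
where $\ell$ is the linking form, with the sign convention fixed by this formula. For a subgroup $K$, we write $K^\perp$ for its annihilator under $\ell$.

\begin{lem}\label{invariance}
Let $B$ be a spin rational homology cobordism from $M$ to $M'$. If $x\in H_1(M)$ and $x'\in H_1(M')$ have the same image in $H_1(B)$, then $f_M(x)=f_{M'}(x')$.
\end{lem}

\begin{proof}
Choose $c\in H_2(B,\partial B)$ with $\partial c=x'-x$. Apply the invariance of $d$ to the spin structure of $B$ and to its twist by $\PD c$.
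\end{proof}

\subsection{Spherical space forms}\label{forms}
For a character $\chi:H_1(M)\to S^1$, put $\hat f_M(\chi)=\sum_xf_M(x)\overline{\chi(x)}$. Suppose now that $M$ is a spherical space form and that $\chi\ne1$. The homology of $M$ twisted by $\chi$ vanishes, because $\pi_1(M)$ is finite and acts trivially on $H_*(S^3)$. Hence the corresponding Reidemeister torsion is a nonzero number. We denote its modulus by $\tau_M(\chi)$.

N\'emethi \cite[Sections 10 and 11]{Nemethi} proved that, for lens spaces and Seifert rational homology spheres with their negative definite orientation, $d/2$ minus the Euler characteristic of the reduced Floer homology differs from Turaev's torsion function by a constant. Spherical space forms have no reduced Floer homology. So, for either orientation,
\begin{equation}\label{nonzero}
|\hat f_M(\chi)|=2\tau_M(\chi)\ne0\qquad(\chi\ne1).
\end{equation}

The torsions are well known; see \cite[Section 5.7]{NN}. If $M$ is a lens space and $c_1,c_2\in H_1(M)$ are the cores of its two solid tori, then
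\begin{equation}\label{lens}
\tau_M(\chi)=|\chi(c_1)-1|^{-1}\,|\chi(c_2)-1|^{-1}.
\end{equation}
Otherwise $M$ is Seifert fibered over $S^2$ with three exceptional fibers $c_1,c_2,c_3$ of multiplicities $a_1\le a_2\le a_3$. The regular fiber has class $c_0=a_jc_j$, and
\begin{equation}\label{seifert}
\tau_M(\chi)=\lim_{z\to1}\frac{|z\chi(c_0)-1|}{\prod_{j=1}^3|z^{1/a_j}\chi(c_j)-1|}\qquad(z\in\R_{>0}).
\end{equation}

\begin{defi}
A spherical sum is \emph{good} if none of its prime summands has first homology cyclic of even order.
\end{defi}

By the classification of spherical space forms \cite[Chapter 6]{Orlik}, the good ones fall into four types. In each case $m$ is odd.
\begin{itemize}
\item[(L)] Lens spaces, with $H_1=\Z/m$.
\item[(I)] Multiplicities $(2,3,5)$, with $H_1=\Z/m$ and $m$ prime to $30$.
\item[(T)] Multiplicities $(2,3,3)$, with $H_1=\Z/3m$.
\item[(D)] Multiplicities $(2,2,n)$ for even $n$, with $H_1=(\Z/2)^2\oplus\Z/m$.
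\end{itemize}
In the last three types, $H_1/\langle c_0\rangle$ is the abelianized triangle group, which is $0$, $\Z/3$ and $(\Z/2)^2$ respectively. So $c_0$ has order $m$. The multiplicities and $m$ determine the Euler number up to sign, and this determines the Seifert invariants. Hence they determine $M$ up to a fiber preserving diffeomorphism, which may reverse orientation. We will use two standard kinds of orientation preserving symmetries.
\begin{itemize}
\item[(S1)] There is a diffeomorphism acting as $-1$ on $H_1(M)$. It reverses the fibers and reflects the base.
\item[(S2)] Two exceptional fibers with equal normalized Seifert invariants can be exchanged by a diffeomorphism that fixes $c_0$ and the third exceptional fiber. This applies to any two fibers of multiplicity $2$. In type (T) it applies to $c_2,c_3$ when $3\nmid m$.
\end{itemize}

In type (D), the $2$-primary components $\epsilon_1,\epsilon_2,\epsilon_3$ of $c_1,c_2,c_3$ are the three elements of order $2$. Let $\omega_j$ be the character of order $2$ with $\omega_j(\epsilon_j)=1$. Formula \eqref{seifert} gives
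\begin{equation}\label{order2}
\tau_M(\omega_j)=a_j/4 .
\end{equation}

\begin{pro}\label{rigidity}
Let $M$ and $M'$ be good spherical space forms with spin structures, and assume $H_1(M)\neq0$. Let $\theta:H_1(M)\to H_1(M')$ be an isomorphism with $f_{M'}\circ\theta=f_M$. Then $\theta$ is induced by an orientation preserving diffeomorphism that matches the spin structures.
\end{pro}

We postpone the proof to the appendix.

\section{Cross-sections of positive scalar curvature}

In this section we need only rational coefficients. We prove the following result.

\begin{thm}\label{rational}
Let $X$ be a spin rational homology $S^1\times S^3$ with a psc metric. Then $X$ has a cross-section $F=N\#k(S^1\times S^2)$, where $N$ is a spherical sum, such that the following hold for the induced spin structure $\s$ on $N$.
\begin{enumerate}[(i)]
\item $\lsw(X)+\h(N,\s)=0$.
\item Every cross-section $(Y,\s)$ with $b_1(Y)=0$ is spin rational homology cobordant to $(N,\s)$.
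\end{enumerate}
\end{thm}

\subsection{The minimal hypersurface and the index}
An area minimizing representative of the generator of $H_3(X)$ is a union, with multiplicities, of disjoint smooth two-sided stable minimal hypersurfaces. The class of a connected two-sided hypersurface is zero or primitive. So one component $F$, suitably oriented, is a cross-section. It admits a psc metric by Schoen--Yau \cite{SY}, and therefore has the form $N\#k(S^1\times S^2)$ by Perelman \cite{Perelman}.

\begin{proof}[Proof of Theorem \ref{rational}(i)]
Let $G$ be the cobordism from $N$ to $F$ obtained by attaching $k$ one-handles. Its signature is zero, and the spin structure of $F$ extends over it. Fix a psc metric $\sigma_0$ on $N$. Since $G$ is the trace of surgeries of codimension $3$, the metric $\sigma_0$ extends to a psc metric on $G$ that is a product near the boundary \cite{Gajer}. Let $\sigma$ be the resulting metric on $F$.

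By \cite[Lemma 4.1]{BLM}, given a two-sided stable minimal hypersurface in a psc $4$-manifold and any psc metric on that hypersurface, there is a psc metric on the $4$-manifold that is the corresponding product near the hypersurface. So $X$ has a psc metric $g$ equal to $dr^2+\sigma$ near $F$.

The manifold $R=G\cup_FX_+(F)$ now has uniformly positive scalar curvature. Let $Z$ be a compact spin manifold bounded by $(N,\s)$. The relative index theorem \cite{Bunke} says that, for complete spin manifolds with uniformly positive scalar curvature outside a compact set, the total index is unchanged by cutting and pasting along compact hypersurfaces with isometric neighborhoods. Hence
\begin{multline*}
\ind(Z\cup_NR)+\ind(\R\times N)\\
=\ind\big(Z\cup_N([0,\infty)\times N)\big)+\ind\big(((-\infty,0]\times N)\cup_NR\big).
\end{multline*}
The second term on each side vanishes by the Lichnerowicz formula. Since $Z\cup_NG$ and $Z$ have the same signature, we get $w(X,g)=w(S^1\times N,dr^2+\sigma_0)$. By \eqref{lambda}, $\lsw(X)=\lsw(S^1\times N)$. The latter equals $-\h(N,\s)$ by constraint (a) of the introduction, in the form \cite[Theorem B]{LRS}.
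\end{proof}

\subsection{Removing the summands $S^1\times S^2$}

\begin{lem}\label{capping}
Let $V$ be a compact connected spin cobordism from $N_0\#k_0(S^1\times S^2)$ to $N_1\#k_1(S^1\times S^2)$, where $N_0,N_1$ are rational homology spheres. Assume that $H_q(\partial V;\Q)\to H_q(V;\Q)$ is onto for $q=1,2$. Let $\alpha_j$ and $\beta_j$ be the circle and the sphere in the $j$-th summand $S^1\times S^2$ of $\partial V$. Let $J$ be any set of indices such that $\{\alpha_j\}_{j\in J}$ is a basis of $H_1(V;\Q)$.

Then attaching $2$-handles along $\alpha_j$ for $j\in J$, and $3$-handles along $\beta_j$ for $j\notin J$, gives a spin rational homology cobordism $\hat V$ from $N_0$ to $N_1$, with
\[
H_1(\hat V)=H_1(V)/\langle\alpha_j:j\in J\rangle .
\]
\end{lem}

\begin{proof}
Each handle removes one summand $S^1\times S^2$ from the boundary, whatever the framing. We frame the $2$-handles so that the spin structure extends.

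By Lefschetz duality, the kernels of $H_q(\partial V;\Q)\to H_q(V;\Q)$ for $q=1$ and $q=2$ are each other's annihilators under the intersection pairing of $\partial V$. The span of $\{\alpha_j\}_{j\in J}$ is a complement of the first kernel. So its annihilator, the span of $\{\beta_j\}_{j\notin J}$, is a complement of the second. The attaching spheres therefore form bases of $H_1(V;\Q)$ and $H_2(V;\Q)$. It follows that $H_1(\hat V;\Q)=H_2(\hat V;\Q)=0$, and by duality $\hat V$ is a rational homology cobordism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}(ii)]
By \eqref{iso}, $W(Y)$ has no rational homology in degrees $1$ and $2$. The same is then true of $X_-(Y)$ and $\tilde X$. Choose the lift of $F$ far enough to the right, so that
\begin{equation}\label{between}
X_-(F)=X_-(Y)\cup_YV
\end{equation}
for a compact connected spin cobordism $V$ from $Y$ to $F$. Let $q=1,2$. The Mayer--Vietoris sequence of \eqref{between} gives $H_q(V;\Q)\cong H_q(X_-(F);\Q)$. The sequence of $\tilde X=X_-(F)\cup_FX_+(F)$ shows that $H_q(F;\Q)$ maps onto this group. Now apply Lemma \ref{capping}.
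\end{proof}

\section{Cobordisms between spherical sums}

All spherical sums in this section carry spin structures.

\begin{defi}
Let $N$ be a good spherical sum. A subgroup $K\subset H_1(N)$ is \emph{realizable} if there is a spin rational homology cobordism $B$ from $N$ to a good spherical sum such that $H_1(N)\to H_1(B)$ is onto with kernel $K$.
\end{defi}

The goal of the section is the following criterion.

\begin{thm}\label{realization}
Let $N$ be a good spherical sum and let $K$ be a direct summand of the group $H_1(N)$. Suppose that $K\subset K^\perp$ and that
\begin{equation}\label{constant}
f_N(x+k)=f_N(x)\qquad\text{for all }x\in K^\perp,\ k\in K .
\end{equation}
Then $K$ is realizable.
\end{thm}

\subsection{Two elementary cobordisms}

\begin{lem}\label{quotient}
Let $B$ be a rational homology cobordism between rational homology spheres $N$ and $S$. Suppose that $H_1(N)\to H_1(B)$ is onto with kernel $K$.
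\begin{enumerate}[(i)]
\item $H^2(B)\to H^2(N)$ is injective, with image $\PD(K^\perp)$.
\item $K\subset K^\perp$, and $H_1(S)\to H_1(B)=H_1(N)/K$ is injective, with image $K^\perp/K$.
\item If $B$ is spin, then $f_S(x+K)=f_N(x)$ for all $x\in K^\perp$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $H_1(B,N)=0$ and $H_2(B,N)$ is finite, $H_2(B,S)\cong H^2(B,N)=0$. This gives both injectivity statements. For both $B$ and $N$ we have $H^2=\operatorname{Hom}(H_1,\Q/\Z)$. So the image in (i) consists of the homomorphisms vanishing on $K$, and these form $\PD(K^\perp)$.

By the exact sequence of $(B,\partial B)$ and duality, $\PD x$ extends over $B$ exactly when the image of $x$ in $H_1(B)$ comes from $H_1(S)$. So $K^\perp$ is the preimage of $H_1(S)$, which proves (ii). Part (iii) follows from Lemma \ref{invariance}.
\end{proof}

\begin{lem}\label{pair}
Let $M,M'$ be good spherical space forms with $H_1(M)\ne0$, and let $\theta:H_1(M)\to H_1(M')$ be an isomorphism with $f_{M'}\circ\theta=-f_M$. Then $\{x-\theta x:x\in H_1(M)\}\subset H_1(M\#M')$ is realizable.
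\end{lem}

\begin{proof}
Proposition \ref{rigidity} identifies $M'$ with $-M$, as spin manifolds, in such a way that $\theta$ becomes the identity. Let $M^\circ$ be $M$ with an open ball removed. Removing an open $4$-ball from $M^\circ\times[0,1]$ gives the required cobordism to $S^3$.
\end{proof}

The cobordism in the next lemma is an instance of Lecuona's construction for Seifert manifolds with complementary legs \cite{Lecuona}. We need in addition to control its kernel and its spin structure.

\begin{lem}\label{prism}
Let $M$ be of type \textup{(D)}. Let $\epsilon\in H_1(M)$ have order $2$, with $\ell(\epsilon,\epsilon)=0$. If $f_M(x+\epsilon)=f_M(x)$ for all $x\in\langle\epsilon\rangle^\perp$, then $\langle\epsilon\rangle$ is realizable.
\end{lem}

\begin{proof}
Call $\epsilon_j$ \emph{balanced} if $\ell(\epsilon_j,\epsilon_j)=0$ and the function $u(x)=f_M(x+\epsilon_j)-f_M(x)$ vanishes on one of the two cosets of $\langle\epsilon_j\rangle^\perp$. By hypothesis $\epsilon$ is balanced.

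Suppose that $\epsilon_j$ is balanced, and write $\{i,j,l\}=\{1,2,3\}$. Then $\langle\epsilon_j\rangle^\perp=\ker\omega_j$, so $\omega_ju=\pm u$. Since $\omega_i\omega_j=\omega_l$, we get $|\hat u(\omega_i)|=|\hat u(\omega_l)|$. Also $\hat u(\chi)=-2\hat f_M(\chi)$ whenever $\chi(\epsilon_j)=-1$. By \eqref{nonzero} and \eqref{order2}, this shows that $a_i=a_l$ and that $u$ is not identically zero. In particular, if $n>2$, only $\epsilon_3$ can be balanced. If $n=2$, the symmetries (S2) permute the $\epsilon_j$ transitively. In either case, any two balanced elements are related by an orientation preserving diffeomorphism.

Next we construct a cobordism. The manifold $M$ is a Dehn surgery on a regular fiber of the Seifert fibration of $S^1\times S^2$ with two fibers of multiplicity $2$. So $M$ is surgery on a link $O\cup O'\subset S^3$ of linking number $2$, where $O$ is a $0$-framed unknot and $O'$ has a rational coefficient. By a reverse slam dunk, make the coefficient of $O'$ an integer, at the cost of adding a small meridian $\mu$ of $O'$ with a nonzero rational coefficient.

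Let $L$ be the lens space given by surgery on $\mu$. Since $O\cup\mu$ is an unlink, we obtain a cobordism from $L$ to $M$ with one $1$-handle, for $O$, and one $2$-handle, for $O'$. The $2$-handle runs algebraically twice over the $1$-handle. Let $B$ be the reversed cobordism, from $M$ to $L$. The only nonzero group $H_*(B,L)$ is $H_1(B,L)=\Z/2$, and $H_1(B,M)\cong H^3(B,L)=0$. So Lemma \ref{quotient} applies. It shows that the kernel of $H_1(M)\to H_1(B)$ is generated by an element $\epsilon'$ of order $2$ with $\ell(\epsilon',\epsilon')=0$, and that $|H_1(L)|=m$. Thus $L$ is good.

The spin$^c$ structures on $M$ that extend over $B$ form a coset of $\PD\langle\epsilon'\rangle^\perp$. On this coset $d$ is invariant under $\PD\epsilon'$, because $\PD\epsilon'$ extends to a class on $B$ that vanishes on $L$. So $\epsilon'$ is balanced. After changing the identification of the incoming end with $M$, we may assume that $\epsilon'=\epsilon$.

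The function $u$ associated with $\epsilon$ vanishes on only one coset. Hence $\s$ is among the spin$^c$ structures that extend over $B$. By Lemma \ref{quotient}(i) its extension has $c_1=0$. It therefore comes from a spin structure on $B$, and this spin structure restricts to $\s$.
\end{proof}

\subsection{The Fourier expansion}
Write a good spherical sum as $N=\#_iN_i$, with each $N_i$ a spherical space form. Then $A=H_1(N)$ is the orthogonal sum of the groups $A_i=H_1(N_i)$. For $a\in A$, let $\chi_a(x)=\exp(2\pi\sqrt{-1}\,\ell(a,x))$. The additivity of $f$ and \eqref{nonzero} give
\begin{equation}\label{expansion}
f_N=\text{constant}+\sum_{a\in\Omega}\gamma(a)\chi_a,\qquad\Omega=\bigcup_i\,(A_i\setminus\{0\}),
\end{equation}
where $\gamma(a)\ne0$ for every $a\in\Omega$. The terms with $a\in A_i$ add up to $f_{N_i}$, up to a constant.

\begin{proof}[Proof of Theorem \ref{realization}]
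We use induction on $|K|$. A product realizes $K=0$, so assume $K\neq0$.

The characters $\chi_a$ and $\chi_b$ agree on $K^\perp$ exactly when $a-b\in K$. By \eqref{constant}, the expansion of $f_N|_{K^\perp}$ involves only characters that are trivial on $K$. Therefore
\begin{equation}\label{cancel}
\sum_{b\in\Omega\cap(a+K)}\gamma(b)=0\qquad\text{for every }a\notin K^\perp .
\end{equation}
We first find a nonzero realizable subgroup $K_1\subset K$. It is enough to realize $K_1$ in the sum of one or two of the $N_i$. Indeed, the resulting cobordism can be summed along an arc with a product cobordism of the other summands.

\smallskip
\emph{Case 1: $K\cap A_i\ne0$ for some $i$.} Suppose that $x\in K\cap A_i$ has odd prime order $p$. The $p$-primary part of $A_i$ is cyclic, so $x=p^ra$ for some generator $a$ of it, and $\ell(x,a)\ne0$ by nondegeneracy. Let $\rho:A\to K$ be a projection onto the direct summand $K$. Then $x=p^r\rho(a)$, and
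\[
\ell(x,a)=\ell(\rho(a),p^ra)=\ell(\rho(a),x)=0,
\]
because $K\subset K^\perp$. This contradiction shows that $K\cap A_i$ is a $2$-group. Hence $N_i$ is of type (D). Since $\ell$ vanishes on $K$ and is nondegenerate on $(\Z/2)^2$, we have $K\cap A_i=\{0,\epsilon\}$ for some $\epsilon$.

Let $a\in A_i$ satisfy $\ell(a,\epsilon)\ne0$. Every $b\in\Omega\cap(a+K)$ has $\ell(b,\epsilon)\ne0$, so $b\in A_i$, and so $b\in\{a,a+\epsilon\}$. Thus \eqref{cancel} reads $\gamma(a)+\gamma(a+\epsilon)=0$. If $x\in A_i$ is orthogonal to $\epsilon$, then $\chi_{a+\epsilon}(x)=\chi_a(x)$, and we obtain
\[
f_{N_i}(x+\epsilon)-f_{N_i}(x)=-2\sum_{a\in A_i,\ \ell(a,\epsilon)\ne0}\gamma(a)\chi_a(x)=0 .
\]
By Lemma \ref{prism}, $K_1=\langle\epsilon\rangle$ is realizable.

\smallskip
\emph{Case 2: $K\cap A_i=0$ for all $i$.} Define subgroups of $A_i$ by
\[
A_{ii}=A_i\cap K^\perp,\qquad A_{ij}=A_i\cap(A_j+K)\quad(j\ne i).
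\]
Their union is $A_i$. To see this, let $a\in A_i\setminus K^\perp$. Since $\gamma(a)\neq0$, the sum \eqref{cancel} has a second term $b\ne a$. As $K\cap A_i=0$, this $b$ lies in some $A_j$ with $j\neq i$.

These subgroups are also mutually orthogonal. Let $a\in A_{ij}$ with $j\ne i$, and choose $b\in A_j$ with $a-b\in K$. If $a'\in A_{ii}$, then $\ell(a,a')=\ell(a-b,a')=0$. If $a'\in A_{il}$ with $l\ne i,j$, choose $b'\in A_l$ with $a'-b'\in K$. Then $\ell(a,a')=\ell(a-b,a'-b')=0$.

It follows that $A_i$ is the union of $A_{ij}$ and of its annihilator in $A_i$. No group is the union of two proper subgroups, and $\ell$ is nondegenerate on $A_i$. So each $A_{ij}$ is either $0$ or $A_i$.

Since $K\ne0$, some $A_i$ is not contained in $K^\perp$. Then $A_{ij}\ne0$ for some $j\ne i$, and $A_{ji}\ne0$ as well. Hence $A_i$ and $A_j$ map isomorphically onto the same subgroup of $A/K$. This defines an isomorphism $\theta:A_i\to A_j$ such that
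\[
K_1=\{a-\theta a:a\in A_i\}\subset K .
\]
By \eqref{constant} with $x=0$, the function $f_N$ vanishes on $K$. So $f_{N_j}\circ\theta=-f_{N_i}$, and $K_1$ is realizable by Lemma \ref{pair}.

\smallskip
\emph{The inductive step.} Let $B_1$ be a cobordism from $N$ to $N'$ that realizes $K_1$. By Lemma \ref{quotient}, $H_1(N')=K_1^\perp/K_1$ and $f_{N'}$ is induced by $f_N$. By \eqref{polar}, the linking form of $N'$ is also induced by that of $N$. Put $K'=K/K_1$. Then $K'^\perp=K^\perp/K_1\supset K'$, and \eqref{constant} holds for $K'$. If $A=K\oplus Q$, then $K_1^\perp=K\oplus(Q\cap K_1^\perp)$, so $K'$ is a direct summand of $H_1(N')$.

By induction, some cobordism $B_2$ realizes $K'$. By Mayer--Vietoris,
\[
H_1(B_1\cup_{N'}B_2)=(A/K_1)/K'=A/K .
\]
So $B_1\cup_{N'}B_2$ realizes $K$.
\end{proof}

We will also need to realize automorphisms. The algebraic step in the next proof is Miller Eismeier's argument \cite[Section 2.4]{ME}.

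\begin{lem}\label{automorphism}
Let $N$ be a good spherical sum, and let $\theta$ be an automorphism of $H_1(N)$ with $f_N\circ\theta=f_N$. Then $\theta$ permutes the nonzero groups $A_i$, and it is induced by a diffeomorphism preserving the orientation and the spin structure.
\end{lem}

\begin{proof}
By \eqref{polar}, $\theta$ preserves $\ell$. Uniqueness of the expansion \eqref{expansion} then shows that $\theta(\Omega)=\Omega$. The nonzero $A_i$ are the maximal nonzero subgroups contained in $\Omega\cup\{0\}$, so $\theta$ permutes them. Proposition \ref{rigidity} realizes each restriction $A_i\to A_j$ by a diffeomorphism $N_i\to N_j$. On the summands with $A_i=0$ we use the identity.

View $N$ as a $3$-sphere with holes, to which the punctured summands are attached. After an isotopy, the diffeomorphisms respect the punctures. They then extend over the holed sphere by a diffeomorphism permuting the holes.
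\end{proof}

\section{Proof of Theorem \ref{main}}

Let $X$ satisfy Assumption \ref{assumption} and have a psc metric. Take the cross-section $F=N\#k(S^1\times S^2)$ of Theorem \ref{rational}. Let $H=H_1(F)$, and let $e$ be the endomorphism of Lemma \ref{cover}. It preserves the torsion subgroup $A=H_1(N)$ of $H$.

\smallskip
\emph{Step 1: $N$ is good.} By \eqref{iso}, Lemma \ref{capping} applies to $W(F)$. It gives a spin rational homology cobordism from $(N,\s)$ to itself. The handles are attached away from the punctured copies of $N$, so Lemma \ref{cover}(i) and Lemma \ref{invariance} give
\begin{equation}\label{functional}
f_N(ex)=f_N((e-1)x)\qquad(x\in A).
\end{equation}
By \eqref{polar}, $\ell(ex,ex)=\ell(ex-x,ex-x)$, that is, $\ell(x,x)=2\ell(ex,x)$. Suppose that some summand of $N$ has cyclic first homology of order $2r$, with generator $x$. Then $\ell(rx,x)=\ell(ex,2rx)=0$, which contradicts the nondegeneracy of the linking form of that summand. So $N$ is good. (Compare Epstein's theorem \cite{Epstein} on punctured lens spaces in $S^4$.)

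\smallskip
\emph{Step 2: construction of $S$.} The Fitting decomposition of the finite $\Z[e]$-module $A$ has the form
\[
A=K_-\oplus K_+\oplus T .
\]
Here $e$ is nilpotent on $K_-$, $e-1$ is nilpotent on $K_+$, and both are invertible on $T$. Iterating \eqref{functional} gives $f_N(e^nx)=f_N((e-1)^nx)$ for all $n\geq 0$. For $x\in K_+$, $y\in T$ and large $n$, this yields
\[
f_N(e^nx+e^ny)=f_N((e-1)^ny)=f_N(e^ny).
\]
The map $e$ is invertible on $K_+\oplus T$. The same argument applies to $K_-$, with $e$ and $e-1$ exchanged. Hence
\begin{equation}\label{flat}
f_N(x+y)=f_N(y)\qquad(x\in K_\pm,\ y\in T).
\end{equation}
By \eqref{polar}, $K_\pm\oplus T\subset K_\pm^\perp$. Since $|K_\pm^\perp|=|K_\mp|\cdot|T|$, the two inclusions force $|K_+|=|K_-|$ and
\[
K_+^\perp=K_+\oplus T .
\]
So $K_+$ satisfies the hypotheses of Theorem \ref{realization}. Let $B$ be a cobordism realizing $K_+$, from $(N,\s)$ to a good spherical sum $(S,\mathfrak t)$. Then $\h(S,\mathfrak t)=\h(N,\s)$. Part (i) and the first statement of part (iii) now follow from Theorem \ref{rational}.

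\smallskip
\emph{Step 3: construction of $\varphi$.} Localization is exact, and every localization of the $\Z[e]$-module $H/A$ is torsion free over $\Z$. So Lemma \ref{cover}(ii) gives
\begin{equation}\label{torsion}
\Tors H_1(X_-(F))=A/K_-,\qquad \Tors H_1(\tilde X)=A/(K_-\oplus K_+)\cong T,
\end{equation}
with $t$ acting on $T$ by $\theta=e(e-1)^{-1}$. By Lemma \ref{quotient}, $H_1(S)\cong K_+^\perp/K_+\cong T$, and $f_S$ corresponds to $f_N|_T$. By \eqref{functional}, $\theta$ preserves this function. Lemma \ref{automorphism} provides a diffeomorphism $\varphi$ of $(S,\mathfrak t)$ with $\varphi_*=\theta$. Since $\theta-1=(e-1)^{-1}$ is invertible, the Wang sequence shows that the mapping torus of $\varphi$ is a homology $S^1\times S^3$. This proves (ii).

\smallskip
\emph{Step 4: the integral homology cobordism.} Let $Y$ be a cross-section with $b_1(Y)=0$ such that $H_1(Y)\to H_1(\tilde X)$ is injective. Apply Lemma \ref{cover} to $Y$, and call the resulting endomorphism $e_Y$. Both $e_Y$ and $e_Y-1$ are injective, hence invertible, on the finite group $H_1(Y)$. So the maps
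\begin{equation}\label{Yiso}
H_1(Y)\to H_1(X_-(Y))\to H_1(\tilde X)
\end{equation}
are isomorphisms. For the cobordism $V$ in \eqref{between}, Mayer--Vietoris then gives
\[
H_1(V)\cong H_1(X_-(F))=H[e^{-1}].
\]

This abelian group is finitely generated, because $V$ is compact. It is also the increasing union of the subgroups $e^{-n}\bar H$, where $\bar H$ is the image of $H$. So it equals $e^{-n}\bar H$ for some $n$, and applying $e^n$ shows that it equals $\bar H$. In particular, $H/A\to H_1(V)/\Tors$ is a surjection of free abelian groups.

Every automorphism of $H_1(\#k(S^1\times S^2))$ is induced by an orientation preserving diffeomorphism fixing a ball. We may therefore choose the summands $S^1\times S^2$ of $F$ so that some of their circles map to a basis of $H_1(V)/\Tors$. Use these circles in Lemma \ref{capping}. By \eqref{torsion}, the resulting cobordism $\hat V$ from $Y$ to $N$ has
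\[
H_1(\hat V)\cong\Tors H_1(V)=A/K_- .
\]
Let $B'=\hat V\cup_NB$. It is a spin rational homology cobordism from $Y$ to $S$, and
\[
H_1(B')=A/(K_-\oplus K_+).
\]

By Lemma \ref{quotient}(ii), the image of $H_1(S)$ in this group is the image of $K_+^\perp=K_+\oplus T$, which is everything. The map from $H_1(Y)$ is the composite
\[
H_1(Y)\to\Tors H_1(V)=A/K_-\to A/(K_-\oplus K_+)=\Tors H_1(\tilde X).
\]
This composite is induced by the inclusion $Y\subset\tilde X$, so it is onto by \eqref{Yiso}. Hence $H_1(B',Y)=H_1(B',S)=0$.

All the relative homology groups are finite. So duality and the universal coefficient theorem give
\[
H_3(B',Y)\cong H^1(B',S)=0,\qquad H_2(B',Y)\cong H^2(B',S)=0,
\]
and likewise with $Y$ and $S$ exchanged. Thus $B'$ is an integral homology cobordism, and Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{poincare}]
By Theorem \ref{main}(iii), $Y$ is integral homology cobordant to $S$, so $H_1(S)=0$. The only spherical space forms with trivial first homology are $S^3$ and $\pm P$. Hence $[Y]=[S]=n[P]$ for some $n\in\Z$, and part (i) gives $\lsw(X)=-n\h(P)=n$. Conversely, any connected sum $S$ of copies of $\pm P$ has a psc metric, and it is a cross-section of the psc manifold $S^1\times S$.
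\end{proof}

\begin{proof}[Proof of Corollary \ref{group}]
The manifold $S$ constructed above is good. By the list in Subsection \ref{forms}, $H_1(S)$ has no element of order $4$.

Let $p$ be an odd prime. The $p$-primary part of $H_1(S)$ is an orthogonal sum of cyclic groups, at most one for each summand of $S$. By Lemma \ref{automorphism}, $\varphi_*$ permutes them. On a group in an orbit of length $r$, the map $\varphi_*^r$ preserves the linking form, so it is $\pm1$. This orbit contributes the factor $t^r\mp1$ to the characteristic polynomial modulo $p$. The factor $t^r-1$ cannot occur, because $\varphi_*-1$ is invertible.
\end{proof}

\appendix
\section{Reidemeister torsion of spherical space forms}

Here we prove Proposition \ref{rigidity}. For lens spaces the argument is the classical one of Reidemeister and Franz. For the other types, we multiply torsions over several characters to reduce to the same independence lemma, which we now recall.

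\begin{lem}[Franz \cite{Franz}; see also \cite{Cohen}]\label{franz}
Let $C$ be a nontrivial cyclic group of odd order. Let $u_1,\dots,u_r$ be generators of $C$, and let $n_1,\dots,n_r$ be integers with sum zero. If $\prod_j|\chi(u_j)-1|^{n_j}=1$ for every character $\chi\neq1$ of $C$, then $\sum_jn_j[u_j]=0$ in the free abelian group on the set $C/\{\pm1\}$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{rigidity}]
Use $\theta$ to identify $H_1(M')$ with $A=H_1(M)$, and mark the data of $M'$ with primes. By \eqref{nonzero}, $\tau_M=\tau_{M'}$. In Steps 1--4 we find a diffeomorphism inducing $\theta$, ignoring orientations and spin structures. By (S1), it is enough to induce $\pm\theta$.

\smallskip
\emph{Step 1: separating the types.} Type (D) is the only one with $|A|$ even. In types (L) and (I), every $c_j$ generates $A$. For a generator $c$ we have $\prod_{\chi\ne1}|\chi(c)-1|=|A|$. So in these types $\prod_{\chi\ne1}\tau_M(\chi)=|A|^{-2}$.

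In type (T), the classes $c_2$ and $c_3$ each generate $A$, while $c_1$ has order $m$. Formula \eqref{seifert} becomes
\[
\tau_M(\chi)=\frac{|\chi(c_1)+1|}{|\chi(c_2)-1|\,|\chi(c_3)-1|}.
\]
Since $\prod_{\zeta^m=1}(\zeta+1)=2$, we get $\prod_{\chi\ne1}\tau_M(\chi)=4|A|^{-2}$. Hence $M$ and $M'$ are both of type (D), or both of type (T), or each of type (L) or (I).

\smallskip
\emph{Step 2: types \textup{(L)} and \textup{(I)}.} Put $\nu(M)=[c_1]+[c_2]$ in type (L), and $\nu(M)=[c_1]+[c_2]+[c_3]-[c_0]$ in type (I). By \eqref{lens}, \eqref{seifert} and Lemma \ref{franz}, $\nu(M)=\nu(M')$.

In type (I) we have $m\ge7$, so $a_j\not\equiv\pm1\pmod m$ and $[c_0]\ne[c_j]$ for $j=1,2,3$. Thus $[c_0]$ is the unique class with a negative coefficient in $\nu(M)$. It follows that $M$ and $M'$ have the same type. In type (I) it also follows that $c_0'=\pm c_0$, so a fiber preserving diffeomorphism $M\to M'$ induces $\pm\theta$.

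In type (L), after renumbering and reorienting the cores, we have $c_1'=c_1$ and $c_2'=c_2$. A lens space with an oriented core $c_1$ is determined up to diffeomorphism by $m$ and the residue $\pm q$ such that $c_2=qc_1$. So there is a diffeomorphism taking $c_1$ to $c_1'$, and it induces $\theta$.

\smallskip
\emph{Step 3: type \textup{(T)}.} Let $C=3A$. It is generated by each of $c_0,c_1,c_0',c_1'$. For a character $\chi\ne1$ of $C$, the product of $\tau_M$ over the three extensions of $\chi$ to $A$ is
\[
\frac{|\chi(c_0)-1|^3}{|\chi(c_1)-1|^3\,|\chi(3c_2)-1|\,|\chi(3c_3)-1|}=\frac{|\chi(c_0)-1|}{|\chi(c_1)-1|^3}.
\]
If $m>1$, Lemma \ref{franz} gives $3[c_1]-[c_0]=3[c_1']-[c_0']$. So $c_1'=\pm c_1$, and therefore $c_0'=\pm c_0$. This also holds trivially when $m=1$.

Hence there is a diffeomorphism $\psi:M\to M'$ such that $\psi_*^{-1}\theta$ is multiplication by some $r\equiv1\pmod m$. If $3\nmid m$, then $A=C\oplus\Z/3$. The symmetry (S2) acts as $1$ on $C$ and as $-1$ on $\Z/3$, so we can arrange that $\psi_*=\theta$.

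If $3\mid m$, write $r=1+sm$. The map $\psi_*^{-1}\theta$ preserves the linking form up to sign, so $r^2\equiv\pm1\pmod{3m}$. Reduction modulo $3$ shows that the sign is positive. Since $r^2\equiv1+2sm\pmod{3m}$, we get $3\mid s$. Thus $\psi_*=\theta$.

\smallskip
\emph{Step 4: type \textup{(D)}.} By \eqref{order2}, $M$ and $M'$ have the same multiplicities, and $\theta$ matches the elements $\epsilon_j$ with the elements $\epsilon'_j$ in a way that respects multiplicities. Let $C=2A$. It is generated by each of $c_0,2c_3,c_0',2c_3'$. For a character $\chi\ne1$ of $C$, the product of $\tau_M$ over the four extensions of $\chi$ is
\[
\frac{|\chi(c_0)-1|^4}{\prod_{j=1}^3|\chi(2c_j)-1|^2}=|\chi(2c_3)-1|^{-2}.
\]
So $2c_3'=\pm2c_3$, by Lemma \ref{franz} if $m>1$ and trivially if $m=1$. Hence there is a fiber preserving diffeomorphism $\psi:M\to M'$ with $\psi_*=\theta$ on $C$. The automorphism $\psi_*^{-1}\theta$ fixes $C$ and permutes those $\epsilon_j$ for which $a_j=2$. It is therefore induced by a composite of symmetries (S2).

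\smallskip
\emph{Step 5: orientations and spin structures.} Let $\psi:M\to M'$ induce $\theta$, and let $\kappa=\pm1$ be its degree. Write the pullback of the spin structure of $M'$ as $\s+\PD x_0$. Then
\[
f_M(x)=f_{M'}(\theta x)=\kappa\,\big(f_M(x+x_0)-f_M(x_0)\big).
\]
Taking Fourier transforms and using \eqref{nonzero}, we find that $\chi(x_0)=\kappa$ for every $\chi\ne1$. Since $|A|\ge3$, there are nontrivial characters $\chi_1,\chi_2$ with $\chi_1\chi_2\ne1$. So $\kappa=\kappa^2=1$, and then $x_0=0$. Thus $\psi$ preserves the orientation and the spin structure.
\end{proof}

\end{document}
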